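\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\def\AA{{\mathbf A}}\def\CC{{\mathbf C}}\def\FF{{\mathbf F}}
\def\NN{{\mathbf N}}\def\QQ{{\mathbf Q}}\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}\def\kk{{\mathbf k}}
\def\cD{{\mathcal D}}\def\cG{{\mathcal G}}\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}
\def\gm{{\mathfrak m}}\def\bm{\overline{\mathfrak m}}\def\bK{\overline K}
\def\ord{\operatorname{ord}}\def\ac{\operatorname{\overline{ac}}}
\def\Re{\operatorname{Re}}\def\WF{\operatorname{WF}}\def\Ss{\operatorname{SS}}

\begin{document}
\title[Non-stationary phase over $p$-adic fields]{Non-stationary phase, wave front sets and equisingularity of $p$-adic local volumes}
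\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the oscillatory integral of a polynomial phase on a $p$-adic ball vanishes as soon as the gradient of the phase is large at the points of the ball over the algebraic closure. No bound on higher derivatives is required, and the residue characteristic only has to be large in terms of the degree and the dimension. We deduce that the wave front set of $|f|^z$, and of any other function of $f$, lies in the relative conormal space of $f$. We also deduce that Igusa zeta functions are locally constant under Thom's condition $(a_f)$, and that the local densities of sets defined by $f$ are locally constant under $(w_f)$. The proof rests on a linking argument for the symplectic action of complex loops.
\end{abstract}

\maketitle

\section*{Introduction}

This paper studies how $p$-adic local volumes vary along regular strata, and in which codirections a function of a $p$-adic polynomial can be singular. Both questions are reduced to one vanishing theorem for oscillatory integrals.

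We first recall the archimedean situation. The local density of a complex analytic set is its multiplicity, and Hironaka \cite{Hi} showed that it is constant along Whitney strata. For families of isolated hypersurface singularities, Fern\'andez de Bobadilla and Pe\l ka \cite{FP} proved that constancy of the Milnor number is enough. By \cite{LS}, this hypothesis amounts to Thom's condition $(a_f)$. Over the reals, Comte \cite{Co} proved that the density is continuous along Verdier strata. On the microlocal side, the distribution $|f|^z$ solves a holonomic system. Kashiwara's description \cite{Ka} of its characteristic variety bounds the wave front set of $|f|^z$ by the relative conormal space $T^*_f$, the closure of the set of multiples of $df$.

Over a $p$-adic field, Cluckers, Comte and Loeser \cite{CCL} proved that local densities exist, and that $(a_f)$- and $(w_f)$-regular stratifications exist. Their paper does not say what these regularity conditions imply for volumes. The theory of densities has since been made motivic and computed on resolutions \cite{Fo,Ra}. Poincar\'e series are known to be trivial along the riso-stratifications of Bradley-Williams and Halupczok \cite{BWH}, which are defined by the existence of isometric trivializations. Thom's condition is much weaker: it does not even yield bi-Lipschitz trivializations \cite{BFN}. As for wave front sets, introduced in this setting by Heifetz \cite{He} and developed in \cite{CHLR}, Aizenbud and Drinfeld \cite{AD} and Aizenbud and Cluckers \cite{AC} proved that large classes of distributions have their wave front sets in Lagrangian varieties. These varieties depend on auxiliary choices, such as a resolution of singularities, and no differential equations are available to single out a canonical one.

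Now let $K$ be a non-archimedean local field with maximal ideal $\gm$, and let $\psi$ be an additive character of conductor $\gm$. Our main result is Theorem \ref{main}. It says that if $\Phi\in K[x_1,\dots,x_n]$ has degree at most $d$, and the residue characteristic exceeds a constant depending only on $n$ and $d$, then
$$
\inf_{x\in\bK^n,\ |x|<1}|\nabla\Phi(x)|>1
\quad\Longrightarrow\quad
\int_{\gm^n}\psi(\Phi(x))\,dx=0 .
$$
The classical statements of this kind \cite{He,DF} cut the ball into pieces on which $\Phi$ is essentially affine, so they need the square of the gradient to dominate the higher derivatives. For a phase $c f(x)+\xi\cdot x$ this covers roughly the range $|c|<|\xi|^2$, whereas the questions above concern arbitrarily large $c$. Van der Corput estimates in one variable are in \cite{Cl11}. In one variable the implication above is elementary, since a polynomial without zeros on a disc has constant norm there. Nothing of the sort holds for gradients in several variables.

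There are two main consequences, valid under the same restriction on the residue characteristic. Theorem \ref{wf} is the $p$-adic counterpart of Kashiwara's bound: every function of a polynomial map $f$ has its wave front set in $T^*_f$. Theorem \ref{equi} is an equisingularity theorem in the line of those of Hironaka and Comte. Under Thom's condition, the image by $f_s$ of the Haar measure of a small ball is locally independent of the parameter $s$, and hence so are the Igusa zeta functions. Under $(w_f)$, which holds along Whitney strata of a hypersurface, the same is true of the local densities of all the sets $f_s^{-1}(D)$. The singularities of $f_s$ may be non-isolated.

The proof of Theorem \ref{main} passes through complex geometry. After transfer to $\CC((t))$, one has to show that the constant coefficient of $\Phi(t,\gamma(t))$, as a function of a jet $\gamma$, has no vanishing cycles, even at infinity. We adjoin negative powers of $t$ to the jets and push cycles down along the symplectic action of the resulting loops. The link between jets and Floer theory is due to Seidel, McLean \cite{Mc} and Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN}, and the use of positive and negative Fourier modes in a linking argument goes back to Benci--Rabinowitz \cite{BR} and Conley--Zehnder \cite{CZ}. Our argument is finite dimensional and uses no Floer homology. Its key point is to let the radius of the circle carrying the loop vary. In Section \ref{complex} the same argument bounds the singular support of the vanishing cycles on the jet spaces of an arbitrary hypersurface. This gives in passing a short new proof of the theorem of \cite{FP} for holomorphic families.

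We do not make the bound on the residue characteristic explicit. Some bound is necessary in Theorem \ref{main}, but we do not know whether its consequences hold over $\QQ_p$ for the remaining primes. Nor do we treat the $(n-1)$-dimensional density of the hypersurface $f_s=0$ itself.

\tableofcontents

\section{Preliminaries}

\subsection{Notation}
Throughout, $K$ is a non-archimedean local field of any characteristic, with valuation ring $\cO$, maximal ideal $\gm=\varpi\cO$ and residue field $\FF_q$ of characteristic $p$. We put $|x|=q^{-\ord x}$, extend the norm to an algebraic closure $\bK$, and write $\bm=\{x\in\bK;\ |x|<1\}$. On $\bK^n$ we use the maximum norm and on $\CC^n$ the Hermitian norm. In both cases $u\cdot v=\sum u_iv_i$. The Haar measure $\mu=dx$ gives volume $1$ to $\cO^n$, and $B(0,r)=(\gm^r)^n$. We abbreviate $B(0,1)$ to $\gm^n$. Finally $\psi$ is an additive character of $K$ which is trivial on $\gm$ and nontrivial on $\cO$.

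\subsection{Densities and wave front sets}\label{defs}
Let $X\subset K^n$ be definable, that is, semi-algebraic or, in characteristic zero, subanalytic. When $K$ has characteristic zero, the sequence $q^{rn}\mu(X\cap B(0,r))$ converges along the residue classes modulo some integer. The average of these limits is the local density $\Theta_n(X)(0)$, see \cite[\S 2]{CCL}.

Let $u$ be a distribution on $K^n$. Following \cite{He}, a covector $(x_0,\xi_0)$ with $\xi_0\ne0$ lies outside the wave front set $\WF(u)$ if there are neighborhoods $U$ of $x_0$ and $V$ of $\xi_0$ with the following property. For each ball $B\subset U$, the distribution $u$ vanishes on the test function $\mathbf 1_B(x)\psi(\lambda\xi\cdot x)$ for all $\xi\in V$ and all $\lambda\in K$ with $|\lambda|$ larger than a constant depending on $B$. The variants attached to subgroups of finite index in $K^\times$ are contained in this set.

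\subsection{Uniformity in the field}
We use the Denef--Pas language, with its sorts for the valued field, the residue field and the value group, and its maps $\ord$ and $\ac$. Call \emph{constructible} a family of functions $H_K:K^e\to\QQ$ which is given, for $p$ large, by a finite sum
\begin{equation}\label{cons}
H_K(a)=\sum_i c_i(q)\,\#Y_{i,K}(a)\;q^{\alpha_{i}(a)}\prod_j\beta_{ij}(a).
\end{equation}
Here $c_i\in\QQ(q)$, the $Y_i(a)$ are definable families of subsets of powers of the residue field, the $\alpha_i,\beta_{ij}$ are definable functions with values in $\ZZ$, and all these data are independent of $K$. By Cluckers and Loeser \cite{CL08}, \cite[\S 9]{CL10}, the volumes of the members of a definable family of subsets of $\cO^n$ form a constructible function.

The following is a variant of the transfer principles of \cite{CL10,CGH}, and is proved in the same way.

\begin{lem}\label{test}
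Let $H$ be constructible. There are integers $p_1$ and $M\geq1$ with the following property. If $p>p_1$ and $H_{\FF_q((t))}(a)=0$ whenever all the coordinates of $a$ have valuation at least $-M$, then $H_K=0$ for every $K$ with residue field $\FF_q$.
\end{lem}

\begin{proof}
We apply Pas's elimination of valued field quantifiers \cite{Pas}, which is valid in all $K$ with $p$ large. It yields finitely many polynomials $h_j\in\ZZ[a]$, among which we include the coordinates, such that the data in (\ref{cons}) depend only on
$$
\xi=(\ac h_j(a))_j\quad\text{and}\quad\nu=(\ord h_j(a))_j .
$$
We set $\nu_j=0$ when $h_j(a)=0$, a case recorded by $\xi_j=0$. The set of values of $(\xi,\nu)$ is a finite union of products $P\times L$, with $P$ defined by a ring formula in the residue field and $L$ a Presburger set, both independent of $K$. After subdividing, we may assume that on $P\times L$ the sets $Y_i$ depend only on $\xi$ and the $\alpha_i,\beta_{ij}$ are affine functions of $\nu$ alone. By \cite{Cl03} we may also assume that $L$ is the image of some $\NN^r$ by an affine map.

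For fixed $\xi\in P(\FF_q)$, the function $H_K$ now becomes an exponential polynomial on $\NN^r$ which depends only on $\FF_q$ and $\xi$. In each variable it satisfies a monic linear recurrence whose order is at most an integer $D$ independent of $q$ and $\xi$. It therefore vanishes identically if it vanishes on $\{0,\dots,D-1\}^r$. Take for $M$ a bound for the $|\nu_j|$ at these finitely many points, for all the sets $L$.
\end{proof}

\section{Non-stationary phase}

\subsection{Two warnings}\label{warn}
One might hope that an oscillatory integral vanishes whenever the gradient of the phase is large on the domain of integration. This is false. Let $p>3$ and $k\ge3$, and consider
$$
\Phi(x)=\varpi^{1-3k}\bigl(x^3/3-\varpi^{2k+1}x\bigr).
$$
Since $2k+1$ is odd, $|\Phi'|\geq q^{k-2}$ on all of $K$. If $\ord x=j<k$, then $\Phi$ maps the ball $x+\varpi^{j+1}\cO$ onto a union of cosets of $\cO$, multiplying all distances by the same factor, so this ball contributes zero to the integral. On $\varpi^k\cO$ one has $\psi(\Phi)=1$. Hence $\int_\gm\psi(\Phi)=q^{-k}\neq0$. The integral detects the critical points $\pm\varpi^{k+1/2}$, which are not defined over $K$.

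Working over $\bK$ does not suffice if $p$ is small. Take $K=\FF_p((t))$, let $\psi$ be a nontrivial character of the constant coefficient, and put $\Phi(x)=(t^{-k}x)^p-t^{-k}x$ with $k\ge1$. Then $|\Phi'|=p^k$ on $\bK$, while $\psi(\Phi)=1$ on $K$.

\subsection{The main theorem}
These are the only two obstructions. Say that $\Phi\in K[x_1,\dots,x_n]$ is \emph{non-stationary} if there is $\delta>1$ such that
$$
|\nabla\Phi(x)|\geq\delta\quad\text{for all }x\in\bm^{\,n}.
$$
The definition makes sense over any nontrivially valued field. The next theorem is proved in Section \ref{proof}.

\begin{theorem}\label{main}
For all $n,d\geq1$ there is an integer $p_0(n,d)$ with the following property. Let $K$ have residue characteristic $p>p_0(n,d)$, and let $\Phi\in K[x_1,\dots,x_n]$ be non-stationary of degree at most $d$. Then
$$
\int_{\gm^n}\psi(\Phi(x))\,dx=0 .
$$
\end{theorem}

The phase $\Phi=x_1$ shows that the threshold $1$ is sharp. As the coefficients of $\Phi$ are unrestricted, the theorem applies to all balls by an affine change of variables: for $\alpha\in K^\times$,
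\begin{equation}\label{ball}
\inf_{x_0+\alpha\bm^{\,n}}|\nabla\Phi|>|\alpha|^{-1}
\quad\Longrightarrow\quad
\int_{x_0+\alpha\gm^n}\psi(\Phi(x))\,dx=0 .
\end{equation}

\section{Jets and loops}\label{loops}

\subsection{Statement}\label{setting}
In this section we work over $\CC$, and (co)homology has coefficients in a field $\kk$. Let $X\subset\CC^n$ be open, let $\Delta\subset\CC$ be a disc centered at $0$, and let $m\geq 1$. Let $\Phi(t,x)=t^{-m}f(t,x)$ with $f$ holomorphic on $\Delta\times X$. The space of $m$-jets $J=X\times(\CC^n)^m$ consists of the polynomials $\gamma=\gamma_0+\gamma_1t+\dots+\gamma_mt^m$ with $\gamma_0\in X$. We put $\pi(\gamma)=\gamma_0$ and
$$
F(\gamma)=\text{the constant coefficient of the Laurent series }\Phi(t,\gamma(t)).
$$
The function $F$ is holomorphic on $J$ and polynomial on the fibers of $\pi$. For a real $C^1$ function $g$ of $x\in\CC^n$, we define $\partial_xg\in\CC^n$ by $dg(v)=\Re(\partial_xg\cdot v)$.

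The following proposition is the heart of the paper. Only the case $\Theta(x,a)=a-a_0$ is needed for Theorem \ref{main}; the general case is used in Section \ref{complex}.

\begin{prop}\label{key}
Let $U\subset X$ be open, let $\Theta:U\times\RR\to\RR$ be of class $C^1$, and put $\theta(\gamma)=\Theta(\gamma_0,\Re F(\gamma))$ on $\pi^{-1}(U)$. Let $C'\subset C$ be compact subsets of $\pi^{-1}(U)$ and let $\eta>0$ be such that
$$
\theta<\eta\ \text{ on }C,\qquad\theta<0\ \text{ on }C' .
$$
Let $r,\rho>0$ be such that the closed $r$-neighborhood $U_r$ of $\pi(C)$ lies in $U$, and the closed $3\rho$-neighborhood of $U_r$ lies in $X$. Assume that, for some $R_0>0$,
\begin{equation}\label{hyp}
\bigl|\partial_a\Theta(x,a)\,\partial_x\Phi(t,x')+\partial_x\Theta(x,a)\bigr|>3\rho+\eta/r
\end{equation}
whenever $x\in U_r$, $|x'-x|\leq3\rho$, $a\in\RR$ and $0<|t|<R_0$. Then the map
$$
H_*(C,C')\longrightarrow H_*\bigl(\pi^{-1}(U),\{\theta<0\}\bigr)
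$$
induced by the inclusion is zero.
\end{prop}

\subsection{The action functional}
Put
$$
\kappa=\rho^2/8,\qquad T=\eta/\kappa .
$$
For $N\geq m$, a \emph{loop} is a Laurent polynomial $\gamma=\sum_{|k|\leq N}\gamma_kt^k$ with $\gamma_k\in\CC^n$. We write $\gamma=\gamma^-+\gamma_0+\gamma^+$ according to the sign of $k$, and set
$$
\|\gamma^\pm\|^2=\sum_{\pm k>0}k^2|\gamma_k|^2 .
$$
By the Cauchy--Schwarz inequality, $|\gamma^+(t)|\leq\frac43\|\gamma^+\|$ for $|t|\le1$ and $|\gamma^-(t)|\leq\frac43\|\gamma^-\|$ for $|t|\geq1$. Let $V^-$ be the vector space of all $\gamma^-$, and let $D^-\subset V^-$ be the ball $\|\gamma^-\|\leq\rho$.

Let $u_0\in\RR$ be such that $e^{u_0}\in\Delta$ and $e^{u_0}<R_0$. Consider the compact set
$$
\cD=\bigl\{(u,\gamma);\ u_0-T\leq u\leq u_0,\ \gamma_0\in U_r,\ \|\gamma^+\|\leq\rho,\ \|\gamma^-\|\leq\rho\bigr\}.
$$
On $\cD$ we have $|\gamma(t)-\gamma_0|<3\rho$ for $|t|=1$. Writing $\oint$ for the mean value over the unit circle, we may thus define, on a neighborhood of $\cD$,
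\begin{gather*}
G(u,\gamma)=\oint\Phi(e^ut,\gamma(t)),\qquad Q(\gamma)=\frac12\sum_kk|\gamma_k|^2,\\
A(u,\gamma)=Q(\gamma)+\Theta\bigl(\gamma_0,\Re G(u,\gamma)\bigr).
\end{gather*}
One should think of $e^u$ as the radius of the circle on which the loop is drawn. We pass between jets and loops by the maps
\begin{align*}
\iota&:C\times D^-\to\cD,&(\gamma,\gamma^-)&\mapsto\bigl(u_0,\ \gamma(e^{u_0}t)+\gamma^-(t)\bigr),\\
\Pi&:\cD\to\pi^{-1}(U)\times V^-,&(u,\gamma)&\mapsto\Bigl(\sum_{k=0}^me^{-ku}\gamma_kt^k,\ \gamma^-\Bigr).
\end{align*}
The composite $\Pi\circ\iota$ is the inclusion. If $\gamma^-=0$, then $G(u,\gamma)$ is the value of $F$ at the first component of $\Pi(u,\gamma)$, and $Q(\gamma)\geq0$. Hence
\begin{equation}\label{link}
\gamma^-=0\ \text{ and }\ A(u,\gamma)<0\quad\Longrightarrow\quad\Pi(u,\gamma)\in\{\theta<0\}\times\{0\}.
\end{equation}

\begin{lem}\label{start}
One can choose $u_0$ such that, for every $N\geq m$, the map $\iota$ takes its values in $\cD\cap\{\|\gamma^+\|<\rho/2\}$, and
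$$
A\circ\iota<\eta\ \text{ on }C\times D^-,\qquad A\circ\iota<0\ \text{ on }C'\times D^- .
$$
\end{lem}

\begin{proof}
The positive part of $\gamma(e^{u_0}t)$ tends to $0$ uniformly on $C$ as $u_0\to-\infty$. This gives the first assertion. Since $Q(\gamma^-)\le0$, it also shows that $Q\circ\iota\leq o(1)$. It remains to prove that $G\circ\iota(\gamma,\gamma^-)\to F(\gamma)$, uniformly in $\gamma$, $\gamma^-$ and $N$.

Choose $z_0\in\Delta$, $z_0>0$, with $|\gamma(z)-\gamma_0|\leq\rho$ for all $|z|\leq z_0$ and $\gamma\in C$. The function
$$
h(z)=\oint t^{-m}f\bigl(zt,\gamma(zt)+\gamma^-(t)\bigr)
$$
is holomorphic for $|z|\leq z_0$, and is bounded there independently of $\gamma$, $\gamma^-$ and $N$. Expand $f(z,\gamma(z)+w)=\sum_jP_j(w)z^j$ for $|w|\le\frac43\rho$. The coefficient of $z^j$ in $h$ is $\oint t^{j-m}P_j(\gamma^-(t))$. Now $P_j(\gamma^-(t))$ is holomorphic for $|t|\geq1$, with value $P_j(0)$ at infinity. So this coefficient is zero for $j<m$, and is $P_m(0)=F(\gamma)$ for $j=m$. By Cauchy's estimates, $G\circ\iota=e^{-mu_0}h(e^{u_0})=F(\gamma)+O(e^{u_0})$ uniformly.
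\end{proof}

We fix $u_0$ as in the lemma.

\subsection{A descending vector field}

\begin{lem}\label{field}
For $N$ large enough, there is a smooth vector field $v$ on a neighborhood of $\cD$ such that
\begin{enumerate}
\item[(a)] $dA(v)<-\kappa$, $\ |d\gamma_0(v)|<r/T$ and $-1\leq du(v)\leq0$;
\item[(b)] $d\|\gamma^+\|^2(v)<0$ at the points where $\|\gamma^+\|\geq\rho/2$;
\item[(c)] $d\|\gamma^-\|^2(v)>0$ at the points where $\|\gamma^-\|\geq\rho/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditions are convex in $v$. A vector that satisfies them at one point also satisfies them at nearby points, when regarded as a constant field in the coordinates $(u,\gamma_k)$. By a partition of unity, it is enough to find a suitable vector at each point $(u,\gamma)$ of $\cD$.

\emph{Case 1: $\max(\|\gamma^+\|,\|\gamma^-\|)\geq\rho/2$.} Let $E$ be the vector with $du(E)=-1$ and $d\gamma_k(E)=-k\gamma_k$. It corresponds to shrinking the circle while keeping the underlying Laurent polynomial fixed. We have
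$$
dG(E)=-\oint t\frac{d}{dt}\Bigl(\Phi(e^ut,\gamma(t))\Bigr)=0,\qquad d\gamma_0(E)=0,
$$
and therefore
$$
dA(E)=dQ(E)=-\|\gamma^+\|^2-\|\gamma^-\|^2\leq-\rho^2/4<-\kappa .
$$
Moreover $d\|\gamma^\pm\|^2(E)=-2\sum_{\pm k>0}k^3|\gamma_k|^2$. So $E$ satisfies (a), (b) and (c).

\emph{Case 2: $\|\gamma^+\|,\|\gamma^-\|<\rho/2$.} Only (a) is at stake, and we look for $v$ with $du(v)=0$. Put
$$
W(t)=\partial_a\Theta\;\partial_x\Phi(e^ut,\gamma(t))+\partial_x\Theta,\qquad W_k=\oint W(t)\,t^k,
$$
the derivatives of $\Theta$ being evaluated at $(\gamma_0,\Re G(u,\gamma))$. If $v_k=d\gamma_k(v)$, then
$$
dA(v)=\Re\sum_{|k|\leq N}(k\overline{\gamma_k}+W_k)\cdot v_k .
$$
If $k\overline{\gamma_k}+W_k\neq0$ for some $k$ with $0<|k|\leq N$, a large vector with only the component $v_k$ satisfies (a). Otherwise
$$
\sum_{0<|k|\leq N}|W_k|^2=\|\gamma^+\|^2+\|\gamma^-\|^2\leq\rho^2 .
$$
On $\cD$, the radius $e^u$ stays in a fixed compact interval, $\gamma(t)$ stays in a fixed compact subset of $X$, and $\oint|\gamma'|^2\leq2\rho^2$. Hence $\oint|W'|^2\leq M_1$ for a constant $M_1$ independent of $N$. If $N$ is large, this gives
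$$
\sum_{|k|>N}|W_k|^2\leq M_1/N^2\leq\rho^2 .
$$
On the other hand $|W(t)|>3\rho+\eta/r$ on the unit circle, by (\ref{hyp}). Parseval's identity now shows that $|W_0|>\eta/r$. So there is $v_0$ with $|v_0|<r/T$ and $\Re(W_0\cdot v_0)<-\eta/T=-\kappa$. The vector with only the component $v_0$ satisfies (a).
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Fix $N$ and $v$ as in Lemma \ref{field}. Let $\chi$ be a smooth function of $\|\gamma^-\|^2$ with values in $[0,1]$, equal to $1$ for $\|\gamma^-\|\leq\rho/2$ and to $0$ for $\|\gamma^-\|\geq\rho$. Let $\phi_\tau$ be the flow of $\chi v$.

A trajectory starting in the image of $\iota$ stays in $\cD$ for $0\leq\tau\leq T$. Indeed, by (a), $u$ remains in $[u_0-\tau,u_0]$ and $\gamma_0$ moves by less than $r$. By (b), $\|\gamma^+\|$ remains at most $\rho/2$. The points with $\|\gamma^-\|=\rho$ are fixed, so this level cannot be crossed.

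The maps $h_\tau=\Pi\circ\phi_\tau\circ\iota$, for $0\leq\tau\leq T$, are thus defined on $C\times D^-$. Put
$$
\Omega=\bigl(\{\theta<0\}\times V^-\bigr)\cup\bigl(\pi^{-1}(U)\times(V^-\setminus\{0\})\bigr).
$$
By (\ref{link}), $\Pi$ sends into $\Omega$ every point at which $A<0$ or $\gamma^-\neq0$. Since $A$ does not increase along the flow, Lemma \ref{start} shows that $h_\tau(C'\times D^-)\subset\Omega$. Since the points of $\iota(C\times\partial D^-)$ are fixed, $h_\tau(C\times\partial D^-)\subset\Omega$ as well. So $h_\tau$ is a homotopy of maps of pairs
$$
(C,C')\times(D^-,\partial D^-)\longrightarrow\bigl(\pi^{-1}(U),\{\theta<0\}\bigr)\times(V^-,V^-\setminus\{0\}),
$$
and $h_0$ is the inclusion.

We claim that the whole image of $h_T$ lies in $\Omega$. This is clear for a trajectory ending at a point with $\gamma^-\neq0$. If a trajectory ends with $\gamma^-=0$, then by (c) it satisfied $\|\gamma^-\|<\rho/2$ at all times. Thus $\chi=1$ along it, and at its endpoint $A<\eta-\kappa T=0$. This proves the claim.

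Hence $h_0$ induces zero in relative homology. Let $o$ be a generator of the top homology of $(D^-,\partial D^-)$. If $c\in H_*(C,C')$ has image $\bar c$ in $H_*(\pi^{-1}(U),\{\theta<0\})$, then $\bar c\times o=h_{0*}(c\times o)=0$. By the K\"unneth formula, $\bar c=0$. \qed

\subsection{Absence of vanishing cycles}
For $x\in X$, let $F_x:\CC^{nm}\to\CC$ be the restriction of $F$ to $\pi^{-1}(x)$.

\begin{cor}\label{const}
Assume that $\inf_{x\in X}|\partial_x\Phi(t,x)|\to\infty$ as $t\to0$. Then, for every $x\in X$, the cohomology sheaves of $RF_{x!}\kk$ are constant on $\CC$.
\end{cor}

\begin{proof}
Let $U\subset X$ be open and let $a_0\in\RR$. Take $\Theta(x,a)=a-a_0$. For any compact pair $(C,C')$ in $(\pi^{-1}(U),\{\Re F<a_0\})$, we may choose $\eta$, $r$ and $\rho$ as in Proposition \ref{key}, and (\ref{hyp}) then holds for small $R_0$. Hence
$$
H_*\bigl(\pi^{-1}(U),\pi^{-1}(U)\cap\{\Re F<a_0\}\bigr)=0 .
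$$
By Poincar\'e duality in the manifold $\pi^{-1}(U)$, this means that the closed subset $\pi^{-1}(U)\cap\{\Re F\geq a_0\}$ has no cohomology with compact supports. Applying this to $U=X$ and to $U=X\setminus\{x\}$ gives $H^*_c(\{\Re F_x\geq a_0\})=0$. The same holds for $cF_x$ with $c\in\CC^\times$, because $c\Phi$ satisfies the same hypothesis. So $\cG=RF_{x!}\kk$ satisfies $R\Gamma_c(H,\cG)=0$ for every closed half-plane $H$.

As $F_x$ is a polynomial, the cohomology sheaves of $\cG$ are locally constant off a finite set $\Sigma$. Let $z_0\in\Sigma$. After a rotation we may assume that, for small $\varepsilon$, the strip $S=\{\Re z_0\leq\Re z<\Re z_0+\varepsilon\}$ meets $\Sigma$ only in $z_0$. This strip is a difference of two closed half-planes, so $R\Gamma_c(S,\cG)=0$. Let $j$ be the inclusion of $S\setminus\{z_0\}$ in $S$. Then $Rj_*j^*\cG$ is a constant complex on $S$, so its cohomology with compact supports also vanishes. The cone of $\cG|_S\to Rj_*j^*\cG$ is supported at $z_0$, and must therefore be zero. Thus the generization map from $\cG_{z_0}$ to a nearby stalk is an isomorphism. The cohomology sheaves of $\cG$ are then locally constant on $\CC$, hence constant.
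\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Fix $n$ and $d$. By quantifier elimination for algebraically closed valued fields, there is a Boolean combination of inequalities $|P(a)|\leq|P'(a)|$, with $P,P'\in\ZZ[a]$, which says in every valued field that the polynomial $\Phi$ of degree at most $d$ with coefficients $a$ is non-stationary.

For $M\geq1$, let $\mathcal T$ be the affine space over $\ZZ[1/2]$ of the polynomials $\Phi=\sum_{j=0}^Mt^{-j}\Phi_j(x)$ with $\deg\Phi_j\leq d$. Comparing the valuations of two Laurent polynomials in $t$ amounts to testing which of their coefficients vanish. So there is a constructible subset $\mathcal T_0\subset\mathcal T$ whose points over any field $k$ are the $\Phi\in\mathcal T(k)$ that are non-stationary over $k((t))$. For $\Phi\in\mathcal T(k)$, let
$$
F_\Phi:\AA^{nM}_k\to\AA^1_k
$$
send $(\gamma_1,\dots,\gamma_M)$ to the constant coefficient of $\Phi(t,\gamma_1t+\dots+\gamma_Mt^M)$.

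\subsection{The field $\CC((t))$}

\begin{lem}\label{overC}
If $\Phi\in\mathcal T_0(\CC)$, then the cohomology sheaves of $RF_{\Phi!}\kk$ are constant.
\end{lem}

\begin{proof}
Let $\delta>1$ be as in the definition of non-stationary, and choose an integer $e\geq1$ with $|t|\delta^e>1$ for the $t$-adic norm. The vector $w(t,x)=\bigl(t\,(\partial\Phi/\partial x_i)^e\bigr)_i$ then has $t$-adic norm $>1$ at every point $x$ whose coordinates are Puiseux series of positive order.

We claim that $|w(t,x)|\geq1$, for the Hermitian norm, at all complex points $(t,x)$ near $(0,0)$ with $t\neq0$. Otherwise the closure of the graph of $w$ over $\{t\ne0\}$ contains a point $(0,0,w_0)$. This closure is an algebraic variety, so it contains a germ of curve through that point which does not lie in $\{t=0\}$. The curve gives Puiseux series $x(t)$ of positive order such that $w(t,x(t))$ has nonnegative order, a contradiction.

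It follows that $|\partial_x\Phi(t,x)|\geq c|t|^{-1/e}$, with $c>0$, for $t$ small and $x$ in a small ball $X$ around $0$. We conclude by Corollary \ref{const}, with $m=M$ and $x=0$.
\end{proof}

\subsection{Phases with bounded poles over $\FF_q((t))$}

\begin{lem}\label{bounded}
For each $M$ there is $p_2(M)$ such that Theorem \ref{main} holds when $K=\FF_q((t))$, $p>p_2(M)$, and the coefficients of $\Phi$ have valuation at least $-M$.
\end{lem}

\begin{proof}
The maps $F_\Phi$ form a morphism $\mathbf F:\mathcal T\times\AA^{nM}\to\mathcal T\times\AA^1$. Let $b:\mathcal T\times\AA^1\to\mathcal T$ be the projection. Consider the \'etale complex $\cG=R\mathbf F_!(\ZZ/2)$ and the adjunction map
\begin{equation}\label{adj}
\cG\longrightarrow b^!Rb_!\cG=b^*Rb_!\cG(1)[2].
\end{equation}
Its cone is constructible, and its formation commutes with base change on $\mathcal T$ \cite{SGA}. The image in $\mathcal T$ of the support of the cone is a constructible set $\mathcal T_1$. If $\Phi\in\mathcal T_0(\CC)$, then (\ref{adj}) is an isomorphism over $\Phi$, by Lemma \ref{overC} and the comparison theorem. So the constructible set $\mathcal T_0\cap\mathcal T_1$ has no complex point, and lies over finitely many primes. Let $p_2(M)\geq2$ be a bound for them.

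Let $p>p_2(M)$ and $\Phi\in\mathcal T_0(\FF_q)$. Then (\ref{adj}) is an isomorphism over $\Phi$, and by d\'evissage the same holds with coefficients $\ZZ/2^j$ for all $j$. Hence $RF_{\Phi!}\QQ_2$ is the pull-back of a complex on $\operatorname{Spec}\FF_q$. By the trace formula, all the fibers of $F_\Phi$ over $\FF_q$ have the same number of rational points. Let $\psi$ be given by a nontrivial character $\psi_0$ of $\FF_q$ applied to the constant coefficient. Then
$$
\int_{\gm^n}\psi(\Phi(x))\,dx=q^{-n(M+1)}\sum_{\gamma\in\FF_q^{nM}}\psi_0(F_\Phi(\gamma))=0 .
$$
Changing the coefficients of $\Phi$ by elements of $\gm$ affects neither the integral nor the property of being non-stationary. So the same holds for any non-stationary $\Phi$ with coefficients in $t^{-M}\cO$. Finally, any other character of conductor $\gm$ is of the form $z\mapsto\psi(\lambda z)$ with $\lambda$ a unit, and $\lambda\Phi$ satisfies the same hypotheses as $\Phi$.
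\end{proof}

\subsection{End of the proof}
For $\Phi$ of degree at most $d$ over $K$, put
$$
H_K(\Phi)=\mu\{x\in\gm^n;\ \Phi(x)\in\gm\}-\mu\{x\in\gm^n;\ \Phi(x)\in1+\gm\}
$$
if $\Phi$ is non-stationary, and $H_K(\Phi)=0$ otherwise. This is a constructible function of the coefficients of $\Phi$. Let $p_1$ and $M$ be given by Lemma \ref{test}, and put $p_0(n,d)=\max(p_1,p_2(M))$. Assume $p>p_0(n,d)$.

Since $\mathbf 1_\gm(z)=\int_\cO\psi(\lambda z)\,d\lambda$, for non-stationary $\Phi$ we have
$$
H_K(\Phi)=\int_{\cO^\times}\bigl(1-\psi(-\lambda)\bigr)\int_{\gm^n}\psi(\lambda\Phi(x))\,dx\,d\lambda .
$$
By Lemma \ref{bounded}, this vanishes when $K=\FF_q((t))$ and the coefficients of $\Phi$ have valuation at least $-M$. By Lemma \ref{test}, $H_K=0$ for every $K$ with residue field $\FF_q$.

Now let $\Phi$ be non-stationary over such a field $K$. Choose a unit $\lambda$ with $\psi(\lambda)\neq1$. For every $c\in K$, the polynomial $(\Phi-c)/\lambda$ is non-stationary. Hence the preimages in $\gm^n$ of $c+\gm$ and of $c+\lambda+\gm$ have the same volume. The integral $I=\int_{\gm^n}\psi(\Phi)$ therefore satisfies $I=\psi(\lambda)I$, and $I=0$. \qed

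\section{Wave front sets}

\subsection{Functions of a polynomial map}
Let $f=(f_1,\dots,f_e):K^n\to K^e$ be a polynomial map. Its \emph{relative conormal space} $T^*_f$ is the Zariski closure in $\AA^n\times\AA^n$ of the set of pairs $(x,\nabla(c\cdot f)(x))$, with $x\in\bK^n$ and $c\in\bK^e$.

\begin{theorem}\label{wf}
Let $f$ have degree at most $d$, and let $p>p_0(n,d)$. Let $h:K^e\to\CC$ be any Borel function such that $h\circ f$ is locally integrable. Then
$$
\WF(h\circ f)\subset T^*_f(K).
$$
If $e=1$ and $\chi$ is a character of $K^\times$, the same inclusion holds for the distributions $\chi(f)|f|^z$, $\Re z>0$, and for all Laurent coefficients of their meromorphic continuation in $z$, whenever it exists (as it does in characteristic zero).
\end{theorem}

\begin{proof}
Let $(x_0,\xi_0)\notin T^*_f(K)$. Then $(x_0,-\xi_0)\notin T^*_f$, and $T^*_f(\bK)$ is closed for the norm topology. So there is $\varepsilon>0$ such that
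$$
|\nabla(c\cdot f)(x)+\xi|>\varepsilon
$$
for all $c\in\bK^e$ and all $x,\xi\in\bK^n$ with $|x-x_0|\leq\varepsilon$ and $|\xi-\xi_0|\leq\varepsilon$. Let $B=x_1+\alpha\gm^n$, with $x_1\in K^n$, $|x_1-x_0|\leq\varepsilon$ and $|\alpha|\leq\varepsilon$. Let $\xi\in K^n$ with $|\xi-\xi_0|\leq\varepsilon$, and let $\lambda\in K$ with $|\lambda|>(\varepsilon|\alpha|)^{-1}$. For every $c\in K^e$, the gradient of $c\cdot f+\lambda\xi\cdot x$ has norm at least $|\lambda|\varepsilon>|\alpha|^{-1}$ on $x_1+\alpha\bm^{\,n}$. By (\ref{ball}),
$$
\int_B\psi(c\cdot f(x))\,\psi(\lambda\xi\cdot x)\,dx=0\qquad\text{for all }c\in K^e .
$$
The image under $f$ of the complex measure $\mathbf 1_B(x)\psi(\lambda\xi\cdot x)\,dx$ thus has zero Fourier transform, and is zero. So $\int_Bh(f(x))\psi(\lambda\xi\cdot x)\,dx=0$. The bound on $\lambda$ does not depend on $h$, so this vanishing persists under analytic continuation in $z$.
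\end{proof}

When $e=1$, the function $\chi(f)|f|^z$ is locally constant where $f\neq0$. Its wave front set is therefore contained in the part of $T^*_f$ lying over $f=0$. In characteristic zero, this is the support of the characteristic cycle of the nearby cycles of $f$ \cite{BMM}.

\subsection{Fourier transforms of exponentials}
Aizenbud and Drinfeld \cite{AD} proved, in characteristic zero, that the Fourier transform of $\psi(P(x))$ is smooth on a dense Zariski open set. For large $p$, the possible singularities can be read off from the gradient of $P$.

\begin{cor}
Let $P\in K[x_1,\dots,x_n]$ have degree at most $d$, and let $p>p_0(n,d)$. Let $\xi_0\in K^n$, and assume that there is no sequence $x_k\in\bK^n$ with $|x_k|\to\infty$ and $\nabla P(x_k)\to\xi_0$. Then, on a neighborhood of $\xi_0$, the distribution $\xi\mapsto\int_{K^n}\psi(P(x)-\xi\cdot x)\,dx$ is the locally constant function obtained by integrating over one sufficiently large ball.
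\end{cor}

\begin{proof}
There is $\varepsilon>0$ such that $|\nabla P(x)-\xi|\geq\varepsilon$ for all $\xi$ near $\xi_0$ and all $x\in\bK^n$ of large norm. The sphere $|x|=q^r$ in $K^n$ is a disjoint union of balls $x_1+\varpi^{-r}\gm^n$, and all points of $x_1+\varpi^{-r}\bm^{\,n}$ have norm $q^r$. For $r$ large we have $\varepsilon q^r>1$, so each of these balls contributes zero by (\ref{ball}). The integrals over larger and larger balls converge, as distributions in $\xi$, to the Fourier transform, and the result follows.
\end{proof}

\section{Local volumes along regular strata}

\subsection{Regularity conditions}
Let $f:K^n\times K^b\to K^e$ be a polynomial map. We denote the coordinates by $(y,s)$ and put $f_s=f(\cdot,s)$. We say that $f$ satisfies (A), respectively (W), at $s_0\in K^b$ if there is a constant $C$ such that
\begin{align}
|\partial_s(c\cdot f)|&\leq C\,|\partial_y(c\cdot f)|,\tag{A}\\
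|\partial_s(c\cdot f)|&\leq C\,|y|\,|\partial_y(c\cdot f)|,\tag{W}
\end{align}
respectively, for all $c\in K^e$ and all $(y,s)$ in a neighborhood of $(0,s_0)$ in $\bK^{n+b}$.

Suppose that $e=1$, that $K$ has characteristic zero, and that $f$ vanishes on the axis $Y=\{y=0\}$. Then (A) follows from Thom's condition $(a_f)$ along $Y$, and (W) is the condition $(w_f)$ along $Y$. In contrast with \cite[\S 4]{CCL}, both are imposed over $\bK$, as \ref{warn} suggests they should be. They say that the $\partial f/\partial s_i$ are integral, in the local ring at $(0,s_0)$, over the ideal $(\partial_yf)$, respectively over $(y)\cdot(\partial_yf)$. They may therefore be tested after embedding a field of definition in $\CC$. In particular:
\begin{enumerate}
\item[(i)] (A) holds if the $f_s$ have isolated singularities at $0$ with constant Milnor number, for $s$ near $s_0$ in $\bK^b$ \cite{LS,Te73};
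\item[(ii)] (W) holds if $Y$ is, near $(0,s_0)$, a stratum of a Whitney stratification of the variety $f=0$ over $\bK$ \cite{BMM,Par}.
\end{enumerate}

\subsection{Constancy of volumes and densities}
Let $\nu_{s,r}$ be the image under $f_s$ of the Haar measure of $B(0,r)$.

\begin{theorem}\label{equi}
Let $f$ have degree at most $d$, and let $p>p_0(n+b,d)$.
\begin{enumerate}
\item[(1)] If $f$ satisfies \textup{(A)} at $s_0$, then for each large enough $r$ there is a neighborhood of $s_0$ on which $\nu_{s,r}$ does not depend on $s$. In particular, if $e=1$, the Igusa zeta functions $\int_{B(0,r)}\chi(f_s)|f_s|^z\,dy$ do not depend on $s$ in this neighborhood.
\item[(2)] If $f$ satisfies \textup{(W)} at $s_0$, then a single neighborhood of $s_0$ works for all large $r$. In particular, if $K$ has characteristic zero, then for every definable $D\subset K^e$ the local density $\Theta_n(f_s^{-1}(D))(0)$ does not depend on $s$ in this neighborhood.
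\end{enumerate}
\end{theorem}

We deduce the theorem from a quantitative statement.

\begin{lem}\label{quant}
Let $\alpha,\beta\in K^\times$. Assume that
$$
|\beta|\,|\partial_s(c\cdot f)|\leq|\alpha|\,|\partial_y(c\cdot f)|
\quad\text{on }\ \alpha\bm^{\,n}\times(s_0+\beta\bm^{\,b})
$$
for all $c\in K^e$. Then the image under $f_s$ of the Haar measure of $\alpha\gm^n$ is the same for all $s\in s_0+\beta\gm^b$.
\end{lem}

\begin{proof}
Let $c\in K^e$ and $\lambda\in K^b$ with $|\lambda|\geq q$. Put
$$
\Phi(y,z)=c\cdot f(\alpha y,s_0+\beta z)+\lambda\cdot z .
$$
By assumption, $|\partial_z\Phi-\lambda|\leq|\partial_y\Phi|$ on $\bm^{\,n+b}$. At a point where $|\partial_y\Phi|<q$, this forces $|\partial_z\Phi|=|\lambda|\geq q$. Thus $\Phi$ is non-stationary, and $\int_{\gm^{n+b}}\psi(\Phi)=0$ by Theorem \ref{main}.

The functions $z\mapsto\psi(\lambda\cdot z)$ with $|\lambda|\geq q$ are all the nontrivial characters of $\gm^b$. So the continuous function
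$$
z\longmapsto\int_{\gm^n}\psi\bigl(c\cdot f(\alpha y,s_0+\beta z)\bigr)\,dy
$$
is constant on $\gm^b$. As $c$ is arbitrary, the image measures have the same Fourier transform, and they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
Take $\alpha=\varpi^{r-1}$ with $r$ large. Under (A), the hypothesis of Lemma \ref{quant} holds for $\beta$ small with $C|\beta|\leq|\alpha|$. Under (W), since $|y|<|\alpha|$ on $\alpha\bm^{\,n}$, it holds for $\beta$ small with $C|\beta|\leq1$, independently of $r$. The last assertion follows because, by \ref{defs}, the density is determined by the numbers $\nu_{s,r}(D)$ for $r$ large.
\end{proof}

\begin{remark}
Let $f\in\ZZ[y,s]$ define a family of isolated singularities at $y=0$, with the same Milnor number for all $s\in\CC^b$. The equations of integral dependence in (i) spread out over some $\ZZ[1/N]$. So for almost all $p$, Lemma \ref{quant} applies with $\alpha=\beta=1$ and any $s_0\in\ZZ_p^b$. Hence, for all $m$ and $a$, the number of solutions $y\equiv0\bmod p$ of
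$$
f_s(y)\equiv a\pmod{p^m}
$$
depends only on $s$ modulo $p$.
\end{remark}

\section{The complex case}\label{complex}

\subsection{Singular supports}
Corollary \ref{const} assumes that the gradient tends to infinity. Proposition \ref{key} also applies when it is only bounded below, and then gives a sheaf-theoretic counterpart of Theorem \ref{wf}.

Let $f$ be a nonconstant holomorphic function on a connected open set $X\subset\CC^n$, and let $\Sigma$ be its critical locus. Let $T^*_f$ be the closure in $T^*X$ of the set of covectors $c\,df(x)$, $c\in\CC$. We use the notation of \ref{setting} with $\Phi=t^{-m}f(x)$, so that $F(\gamma)$ is the coefficient of $t^m$ in $f(\gamma(t))$. Put
$$
Z=\{\gamma\in J;\ \Re F(\gamma)\geq0\},\qquad\cV_m=R\pi_!\kk_Z .
$$
This complex is the topological analogue of the exponential sum of $f$ modulo $t^{m+1}$. It is $\RR$-constructible, because $Z$ is subanalytic in $X\times\mathbf P^{nm}(\CC)$. If $x\notin\Sigma$, then $F_x$ is a coordinate on $\pi^{-1}(x)$, so $\cV_m$ is supported on $\Sigma$. We write $\Ss$ for the singular support of \cite{KS}.

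\begin{theorem}\label{ss}
For all $m\geq1$ one has $\Ss(\cV_m)\subset T^*_f$.
\end{theorem}

\begin{proof}
The Verdier dual of $\cV_m$ is a shift of $\cV'=R\pi_*R\Gamma_Z\kk_J$. Duality acts on singular supports by the antipodal map, which preserves $T^*_f$. So it is enough to treat $\cV'$.

Let $(x_0,\xi_0)\notin T^*_f$. Choose $\rho>0$ such that the closed ball of radius $5\rho$ around $x_0$ lies in $X$, and
$$
|c\,\partial_xf(x')+\xi|>5\rho
$$
for all $c\in\CC$, $|x'-x_0|\leq5\rho$ and $|\xi-\xi_0|\leq5\rho$. Let $\cW=\{(x,\xi);\ |x-x_0|<\rho,\ |\xi-\xi_0|<\rho\}$. By the definition of $\Ss$ \cite[5.1.2]{KS}, we must show that $(R\Gamma_{\{g\geq0\}}\cV')_{x_1}=0$ for every real $C^1$ function $g$ with $g(x_1)=0$ and $(x_1,\partial_xg(x_1))\in\cW$. This stalk is the direct limit, over the neighborhoods $U$ of $x_1$, of the cohomology of the pairs
$$
P(U)=\bigl(\pi^{-1}(U),\ \pi^{-1}(U)\cap(\{\Re F<0\}\cup\{g\circ\pi<0\})\bigr).
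$$

Let $U$ be a ball of radius $2r$ around $x_1$, so small that $(x,\partial_xg(x))\in\cW$ on $U$. Let $U'$ be a concentric ball of radius less than $r$ on which $g<\eta:=\rho r$. Let $(C,C')$ be a compact pair in $P(U')$. Put
$$
\Theta(x,a)=g(x)-\lambda\min(a,0)^2 .
$$
Then $\theta<\eta$ on $C$, and $\theta<0$ on $C'$ if $\lambda>0$ is large. Condition (\ref{hyp}) holds because $3\rho+\eta/r<5\rho$. The set $\{\theta<0\}$ is contained in the second member of $P(U)$. By Proposition \ref{key}, the inclusion of $P(U')$ in $P(U)$ is zero in homology, hence in cohomology. The direct limit is therefore zero.
\end{proof}

\subsection{Equimultiplicity}

\begin{cor}
Assume that $f$ vanishes on $\Sigma$. Consider a complex analytic Whitney stratification of $\Sigma$ with connected strata, such that the Euler characteristic of the Milnor fiber of $f$ is constant on each stratum. Then the cohomology sheaves of all the $\cV_m$ are locally constant on each stratum. In particular, the multiplicity of $f$ is constant on each stratum.
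\end{cor}

\begin{proof}
By \cite[\S 2]{PP}, the part of $T^*_f$ lying over $\Sigma$ is the support of the characteristic cycle of the reduced Euler characteristic of the Milnor fiber. It is therefore contained in the union of the conormal bundles of the strata, and by Theorem \ref{ss} so is $\Ss(\cV_m)$. A complex Whitney stratification satisfies Verdier's condition \cite{Te82}, so it is a $\mu$-stratification in the sense of \cite{KS}, by \cite{Tr}. The first assertion follows from \cite[8.4.1]{KS}.

The stalk of $\cV_m$ at $x$ is $H^*_c(\{\Re F_x\geq0\})$. It is nonzero in degree $2nm$ if and only if $\{\Re F_x\geq0\}$ is all of $\CC^{nm}$, that is, if and only if $F_x=0$. The multiplicity of $f$ at $x$ is the least $m$ with $F_x\neq0$. It is thus constant on each stratum.
\end{proof}

If $f$ is the total function of a holomorphic family of isolated singularities with constant Milnor number, then $\Sigma$ is the parameter axis and $T^*_f$ is conormal to $\Sigma$ along it \cite{LS}. The proof above shows that $f$ has constant multiplicity along the axis, and hence that all members of the family have the same multiplicity. This last statement is the theorem of \cite{FP}.

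\end{document}
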